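\documentclass[11pt]{article}

\usepackage{fullpage}
\usepackage{amsmath, amsfonts, amssymb, amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\TV}{\operatorname{\mathsf{TV}}}
\newcommand{\Var}{\operatorname{\mathsf{Var}}}
\newcommand{\Ent}{\operatorname{\mathsf{Ent}}}
\newcommand{\aut}{\operatorname{\mathsf{aut}}}
\newcommand{\inj}{\operatorname{\mathsf{inj}}}

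\title{Sharp Thresholds and Error Curves for \\ Detecting Any Planted Subgraph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We consider testing whether a random copy of an arbitrary graph $H=H_n$ has been added to $G(n,p)$. For every $H$, we prove that the passage from contiguity to strong detection takes place within a factor $1+o(1)$ in the odds of an edge. Before this point the likelihood ratio is governed by counts of bounded subgraphs. Away from exceptional densities it is log-normal with an explicit variance, which gives the exact limiting error. The total variation distance jumps from $0$ to $1$ if and only if no bounded subgraph count is informative at the threshold. If counts with up to $D$ edges are uninformative, the scaling window has relative width $O(D^{-1/2})$, and inside it the likelihood ratio condenses as in the random energy model. The planted star attains this width.
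\end{abstract}

\tableofcontents

\section{Introduction}

A basic way to model hidden structure in a network is to place a copy of a graph $H$ at a random location in an Erd\H{o}s--R\'enyi graph. The density at which the copy stops being detectable has been studied for many choices of $H$, including trees and matchings \cite{MST,AALRS,WM}, and there are bounds for general $H$ \cite{EH}. The way in which detection fails is known in far fewer cases, and two different behaviors have been found.

For a planted matching, the likelihood ratio is log-normal and the optimal error varies smoothly as the density changes by constant factors \cite{Janson94a,WM}. For a planted star, Narang, Perkins and Wee \cite{NPW} showed that the error passes from $0$ to $1$ in a window of relative width $(\log n)^{-1/2}$. In that window the likelihood ratio is asymptotically constant under the null, like the normalized partition function of the random energy model (REM) at its critical temperature. Both analyses rest on an explicit form of the likelihood ratio, which is unavailable for most graphs.

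This paper asks what happens for all other graphs. When is the detection threshold sharp, how wide is its window, and what is the optimal error? The first question is one of the three that Elimelech and Huleihel \cite{EH} put forward for a general theory. For monotone properties of random graphs, the corresponding answer is Friedgut's theorem that coarse thresholds have local causes \cite{Friedgut}. That theorem does not apply here, since the optimal test changes with the density and is evaluated under two measures. We prove its counterpart for detection, and show that the matching and the star exhibit the two general mechanisms.

\subsection{Summary of contributions}

\paragraph{A sharp threshold for every graph} Any test with vanishing Type-I error and non-vanishing power can be upgraded to a test with vanishing total error, at the cost of an arbitrarily small relative change in the density. This holds for all $H$ and all densities, in both $G(n,p)$ and $G(n,m)$.

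\paragraph{The error curve} Until strong detection becomes possible, counts of bounded subgraphs carry all the information. Apart from densities at which some fixed graph, or its complement, is at the edge of appearing, one expects Gaussian behavior. We prove it for $p$ bounded away from $1$: the total variation distance follows an explicit curve $2\Phi(\sigma/2)-1$, and it can leave this curve only by jumping to $1$.

\paragraph{Scaling window and condensation} We give a necessary and sufficient condition on $H$ for the jump to start from $0$, and a bound on its width that is attained by stars. Inside the window the likelihood ratio concentrates under the null, so that the optimal test errs only under the alternative.

\subsection{Problem formulation}

Let $H$ be a graph on $[n]$ with $k\ge1$ edges. We identify graphs on $[n]$ with their edge sets. Let $\bH$ and $\bH'$ be uniformly random relabelings of $H$ and let $G_0\sim G(n,p)$, all independent. The \textbf{null} distribution $\PP_0$ is the law of $G_0$, and the \textbf{planted} distribution $\PP_1$ is the law of $G_0\cup\bH$. We measure the strength of the signal by
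\[
\lambda=\frac{1-p}{p}\in(0,\infty).
\]
If $X_J(G)$ denotes the number of copies of $J$ in $G$, the likelihood ratio is
\begin{equation}\label{eqLR}
\Lambda(G)=\Lambda_\lambda(G)=p^{-k}\,\PP(\bH\subseteq G)=\frac{X_H(G)}{\E_0X_H}.
\end{equation}
Write $\TV(\lambda)=\TV(\PP_0,\PP_1)$. The smallest possible sum of Type-I and Type-II errors is
\begin{equation}\label{eqTV}
1-\TV(\lambda)=\E_0[\Lambda\wedge1].
\end{equation}
The function $\TV$ is continuous and nondecreasing (see Section~\ref{secHyper}), with limits $0$ and $1$. Let $\lambda_c$ be the least $\lambda$ with $\TV(\lambda)=1/2$. \emph{Strong detection} is possible when $\TV\to1$.

For an unlabeled graph $J$ without isolated vertices, and for an integer $D\ge1$, put
\begin{equation}\label{eqSNR}
a_J(\lambda)=\lambda^{e(J)}\frac{X_J(H)^2}{X_J(K_n)},
\qquad
\chi^2_D(\lambda)=\sum_{1\le e(J)\le D}a_J(\lambda)=\sum_{j=1}^D\lambda^j\,\E\binom{|\bH\cap\bH'|}{j},
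\end{equation}
with $a_J=0$ if $H$ contains no copy of $J$. Thus $a_J$ is the squared signal-to-noise ratio of the signed count of $J$, and $\chi^2_D$ is the squared degree-$D$ advantage of the low-degree method \cite{KWB}.

\paragraph{Notation} In asymptotic statements $n\to\infty$, and $H$ and $\lambda$ may depend on $n$ in any way. A graph $J$ has $v(J)$ vertices, $e(J)$ edges and $\aut(J)$ automorphisms. The \emph{power} of a test is its probability of rejecting under $\PP_1$. We write $\Phi$ for the standard normal distribution function and $x_+=\max(x,0)$.

\subsection{Main results}

\begin{theorem}\label{thmSharp}
For all $n$, $H$, $\lambda>0$ and $\eta\in(0,1)$,
\begin{equation}\label{eqMain}
\E_0\big[\Lambda_\lambda^{1+\eta}\big]\le\frac{1}{1-\TV\big(\frac{1+\eta}{1-\eta}\lambda\big)}.
\end{equation}
Consequently, if some test at $\lambda$ has Type-I error $o(1)$ and power bounded away from zero, then $\TV((1+\eps)\lambda)\to1$ for every fixed $\eps>0$.
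\end{theorem}

To read this as a threshold statement, take any scale $\lambda=\lambda_n$ and pass to a subsequence along which $\TV(x\lambda)$ converges for all rational $x>0$. Let $x_*\in[0,\infty]$ be the infimum of those $x$ for which the limit is $1$. For $x>x_*$ strong detection is possible. For $x<x_*$ the likelihood ratio is bounded in $L^{1+\eta}$ for some $\eta>0$, and so $\PP_1$ is contiguous to $\PP_0$. There is no intermediate phase. The next theorem describes the whole range $x<x_*$.

\begin{theorem}\label{thmBelow}
Suppose that $\limsup\TV((1+\eps)\lambda)<1$ for some fixed $\eps>0$. Then $a_J(\lambda)=O(1)$ for each fixed $J$, and the following hold.
\begin{enumerate}[(i)]
\item For every $\theta>0$ there is a constant $D$ such that, for large $n$, some affine combination $f$ of the counts $X_J$ with $e(J)\le D$ satisfies $\E_0|\Lambda-f|\le\theta$.
\item Assume that $p$ is bounded away from $1$ and that
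\begin{equation}\label{eqGeneric}
np^{s}\to0\quad\text{or}\quad np^{s}\to\infty\qquad\text{for each rational }s>0.
\end{equation}
Pass to a subsequence along which $a_J(\lambda)\to c_J$ for every connected $J$. Then
\[
\sigma^2:=\sum_{J\textnormal{ connected}}c_J<\infty,
\]
and under $\PP_0$ the likelihood ratio converges in law to $e^{\sigma W-\sigma^2/2}$ with $W\sim\cN(0,1)$. In particular $\TV(\lambda)\to2\Phi(\sigma/2)-1$.
\end{enumerate}
\end{theorem}

Under the assumptions of (ii), the limiting curve for an arbitrary graph is therefore
\[
\TV(x\lambda)\to
\begin{cases}
2\Phi\Big(\frac12\sqrt{\sum_{J\text{ connected}}c_Jx^{e(J)}}\Big)-1,&x<x_*,\\
1,&x>x_*.
\end{cases}
\]

\begin{remark}
Condition \eqref{eqGeneric} holds if $p=n^{-o(1)}$, or if $p=n^{-b+o(1)}$ with $b$ irrational. Up to passing to subsequences, it excludes only the densities $p\asymp n^{-b}$ with $b>0$ rational. It cannot be dropped, since a planted triangle at $p\asymp1/n$ gives a Poisson limit. By \eqref{eqLR}, the result is also a limit theorem for counts of arbitrarily large subgraphs: $X_H/\E_0X_H$ is asymptotically log-normal (possibly degenerate) for $x<x_*$, and tends to $0$ in probability for $x>x_*$.
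\end{remark}

We turn to the transition itself.

\begin{theorem}\label{thmWindow}
For all $n$, $H$, $\lambda>0$, $t\in(0,1)$ and $D\ge1$,
\[
\TV\big((1-t)\lambda\big)^2\le\chi^2_D(\lambda)+\frac{16}{t^2D}\log\frac1{1-\TV(\lambda)}.
\]
In particular, if
\begin{equation}\label{eqD}
D\to\infty\qquad\text{and}\qquad\chi^2_D(2\lambda_c)\to0,
\end{equation}
then for every fixed $\gamma>0$,
\[
\TV\Big(\big(1-\tfrac{\gamma}{\sqrt D}\big)\lambda_c\Big)\le\frac4\gamma+o(1),
\qquad
\TV\Big(\big(1+\tfrac{\gamma}{\sqrt D}\big)\lambda_c\Big)\ge1-e^{-\gamma^2/64}-o(1).
\]
\end{theorem}

This yields the analogue of Friedgut's theorem. Its third condition refers only to $H$ and $n$.

\begin{corollary}\label{corFriedgut}
Let $\rho_j=\big(\E\binom{|\bH\cap\bH'|}{j}\big)^{1/j}$. The following are equivalent.
\begin{enumerate}[(i)]
\item For every $\eps\in(0,1)$, $\TV((1-\eps)\lambda_c)\to0$ and $\TV((1+\eps)\lambda_c)\to1$.
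\item $a_J(\lambda_c)\to0$ for every fixed graph $J$.
\item $\rho_j=o(\max_i\rho_i)$ for every fixed $j$.
\end{enumerate}
If they fail, then $\limsup\TV(x\lambda_c)>0$ for every fixed $x>0$.
\end{corollary}

Rough estimates often suffice to verify \eqref{eqD}, even when $\lambda_c$ is unknown.

\begin{corollary}\label{corSmall}
Fix $c>0$. Suppose that $H$ has at most $n^{1/2-c}$ non-isolated vertices and has a subgraph of average degree $d\to\infty$. Then \eqref{eqD} holds with $D\asymp\min(d,\log n)^2$. Thus the threshold is sharp, and its window has relative width $O(1/d+1/\log n)$.
\end{corollary}

\begin{remark}\label{remStar}
The order $D^{-1/2}$ cannot be improved. For a star with $(\log n)^2\ll k\ll\sqrt n$, it is shown in \cite[Theorem 1.1 and Remark 1.2]{NPW} that $\lambda_c\sim2n\log n/k^2$ and that the window has relative width of order $(\log n)^{-1/2}$. On the other hand, $\chi_D^2(2\lambda_c)\le\frac2n\sum_{j\le D}(5\log n)^j/j!$ for large $n$, which is $o(1)$ for $D=\lfloor(\log n)/10\rfloor$.
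\end{remark}

The condensation seen for stars is equally general.

\begin{theorem}\label{thmCond}
For all $n$, $H$ and $D\ge1$,
\begin{equation}\label{eqCond}
\int_0^\infty\Big(\Var_0(\Lambda_\lambda\wedge1)-\chi^2_D(\lambda)\Big)_+\frac{\ud\lambda}{\lambda}\le\frac8D.
\end{equation}
Suppose further that \eqref{eqD} holds and that $\TV((1+\gamma/\sqrt D)\lambda_c)\to T(\gamma)$ for all $\gamma\in\mathbb R$. If $T$ is continuous at $\gamma$, then at $\lambda=(1+\gamma/\sqrt D)\lambda_c$,
\[
\Lambda\to1-T(\gamma)\qquad\text{in probability under }\PP_0.
\]
If also $T(\gamma)>0$, the likelihood ratio test has Type-I error $o(1)$.
\end{theorem}

\begin{remark}
For stars, in the parametrization of \cite{NPW}, the limiting constant is $\Phi(\gamma/\sqrt2)$. Proposition 1.5(ii) of that paper gives the value $1/2$ throughout the window. In view of \eqref{eqTV}, that value is correct only at the center.
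\end{remark}

The sharp threshold persists in the model of \cite{NPW}, where the number of edges is fixed. For $k\le m\le\binom n2$, let $\PP_0^m=G(n,m)$, and let $\PP_1^m$ be the law of $\bH$ together with $m-k$ uniformly chosen further edges.

\begin{theorem}\label{thmGnm}
Fix $\eps>0$, and let $k\le m$ and $(1+\eps)m\le m'\le\binom n2$. If some test of $\PP_0^{m'}$ against $\PP_1^{m'}$ has Type-I error $o(1)$ and power bounded away from zero, then $\TV(\PP_0^m,\PP_1^m)\to1$.
\end{theorem}

\begin{remark}
Theorems \ref{thmSharp}, \ref{thmWindow}, \ref{thmCond} and \ref{thmGnm} use only that $\bH$ is uniform on an orbit of a group permuting the coordinates, with $\chi_D^2$ defined by the last expression in \eqref{eqSNR}. They therefore hold for planted hypergraphs as well. We do not give a formula for the exact position of the jump, or for the profile $T$.
\end{remark}

\subsection{Related work}

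\paragraph{Arbitrary planted subgraphs} Elimelech and Huleihel \cite{EH} bound the detection threshold of a general graph in terms of its size, degrees and density, and find sharp transitions under additional conditions. Gaussian versions of the problem are studied in \cite{ABDL,CPR}, and constant-degree tests in \cite{YZZ}. For recovery, all-or-nothing transitions and error curves are obtained under density assumptions in \cite{MNSSZ,LPRZ}. Following \cite{HKKLMT}, Chen and Li \cite{CL} show at $p\asymp1/n$ that $\chi_D^2\to0$ implies indistinguishability after resampling noise, if $H$ has treewidth $o(D/\log n)$. Theorem~\ref{thmWindow} has a similar conclusion. It needs no structural hypothesis and allows any $p$, but it assumes that strong detection fails at a slightly larger signal.

\paragraph{Exact error curves} Besides the work on matchings and stars \cite{Janson94a,WM,NPW}, Mossel, Sly and Sohn \cite{MSS} determine the optimal power in sparse block models and planted factor graphs, below the weak recovery and Kesten--Stigum thresholds. Our proof of Theorem~\ref{thmBelow}(ii) follows the plan of small subgraph conditioning \cite{RW,Janson95} and uses Janson's limit theorem for signed counts \cite{Janson94b,JLR}. That plan normally needs a sharp estimate of $\E_0\Lambda^2$, which may diverge in our setting. We use instead a second moment restricted to small overlaps, an idea related to the low-overlap likelihood norm of \cite{FP}.

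\section{Connection to hypercontractivity}\label{secHyper}

Let $\lambda<\lambda'$, with densities $p>p'$. Inserting each absent edge independently with probability $(p-p')/(1-p')$ turns a sample $G'$ at $\lambda'$ into a sample $G$ at $\lambda$. This is true under the null, and under the alternative conditionally on $\bH$. Hence $\TV$ is nondecreasing, and
\begin{equation}\label{eqSprinkle}
\Lambda_\lambda(G)=\E_0[\Lambda_{\lambda'}(G')\mid G].
\end{equation}
The functions $\xi_S=\prod_{e\in S}\xi_e$, where $\xi_e=(\1\{e\in G\}-p)/\sqrt{p(1-p)}$, form an orthonormal basis under $\PP_0$. Since $\1\{e\in G\}/p=1+\sqrt\lambda\,\xi_e$ and $\PP_0(e\in G'\mid G)=\1\{e\in G\}p'/p$,
\begin{equation}\label{eqFourier}
\Lambda=\sum_S\lambda^{|S|/2}\,\PP(S\subseteq\bH)\,\xi_S,
\qquad
\E_0[\xi'_S(G')\mid G]=(\lambda/\lambda')^{|S|/2}\xi_S(G),
\end{equation}
where $\xi'_S$ is the basis at $p'$. In particular $1+\chi_D^2\le\E_0\Lambda^2$, and decreasing $\lambda$ acts on $\Lambda$ as a noise operator.

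We measure the effect of this noise by the R\'enyi divergences
\[
R_\alpha(\lambda)=\frac{\log\E_0\Lambda^\alpha}{\alpha-1}\quad(\alpha>0,\ \alpha\ne1),
\qquad
R_1(\lambda)=\E_1\log\Lambda.
\]

\begin{proposition}\label{propRenyi}
For all $n$, $H$, $\lambda>0$ and $0<\alpha\le\beta$,
\[
R_\beta\Big(\frac\alpha\beta\,\lambda\Big)\le R_\alpha(\lambda).
\]
\end{proposition}

For an arbitrary density in Gaussian space, hypercontractivity gives such a bound for $1<\alpha\le\beta$, with $(\alpha-1)/(\beta-1)$ in place of $\alpha/\beta$. It cannot pass from an exponent below $1$ to an exponent above $1$. That passage is what we need, because exponents below $1$ describe singularity and exponents above $1$ give contiguity. Indeed, $x^{1-\eta}\ge x\wedge1$ and \eqref{eqTV} show that
\begin{equation}\label{eqLowOrder}
R_{1-\eta}(\lambda)\le\frac1\eta\log\frac1{1-\TV(\lambda)}\qquad(0<\eta<1).
\end{equation}
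The passage is made possible by symmetry.

\begin{fact}\label{factSym}
Under $\PP_1$, the random variable $\Lambda(G)$ is independent of $\bH$. The same holds under $\PP_1^m$.
\end{fact}
\begin{proof}
A permutation of $[n]$ that maps one copy of $H$ to another also maps the corresponding conditional laws of $G$ to each other, and it preserves $\Lambda$.
\end{proof}

So functions of $\Lambda$ obey the concentration inequalities of a product measure, although $\PP_1$ is a mixture. Without symmetry Theorem~\ref{thmSharp} fails: if an easily detected graph is planted only with probability $1/2$, the total variation distance stays near $1/2$ and there is no contiguity.

The proof of Proposition~\ref{propRenyi} is modeled on Gross's derivation of hypercontractivity from a logarithmic Sobolev inequality \cite{Gross}. At $\alpha=1$ our differential inequality bounds $\Var_1(\log\Lambda)$ by the derivative of the relative entropy. This is the mechanism of Salez's cutoff theorem for non-negatively curved diffusions started at a point \cite{Salez}. The bound $D^{-1/2}$ is also reminiscent of the decoding window of a linear code with minimum distance $D$ \cite{TZ}.

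\section{Differentiating the likelihood ratio}

This section is devoted to Proposition~\ref{propRenyi}. Put $u=\log\lambda$, so that $\mathrm dp/\mathrm du=-p(1-p)$. For each pair $e$ let $\Lambda_e^-=\Lambda(G\setminus e)$ and $\Lambda_e^+=\Lambda(G\cup e)$, and note that $\Lambda_e^-\le\Lambda_e^+$. For $\alpha>0$ define
\[
Z_\alpha=\E_0\Lambda^\alpha,
\qquad
\cE_\alpha=p(1-p)\sum_e\E_0\int_{\Lambda_e^-}^{\Lambda_e^+}(y-\Lambda_e^-)\,y^{\alpha-2}\ud y.
\]
The integrals converge even when $\Lambda_e^-=0$. We will use Taylor's formula in the form
\begin{equation}\label{eqTaylor}
a^\alpha-b^\alpha-\alpha b^{\alpha-1}(a-b)=\alpha(\alpha-1)\int_a^b(y-a)\,y^{\alpha-2}\ud y\qquad(a\ge0,\ b>0).
\end{equation}

\begin{lemma}\label{lemDeriv}
$\partial_uZ_\alpha=\alpha(\alpha-1)\cE_\alpha$.
\end{lemma}
\begin{proof}
Give each pair its own probability $p_e$, so that $\Lambda(G)=\E\prod_{e\in\bH}(\1\{e\in G\}/p_e)$. The set $\{\Lambda>0\}$ does not depend on these probabilities. Neither $\Lambda_e^-$ nor $p_e(\Lambda_e^+-\Lambda_e^-)$ depends on $p_e$, so $p_e\,\partial\Lambda_e^+/\partial p_e=\Lambda_e^--\Lambda_e^+$. Since $Z_\alpha=\E_0[p_e(\Lambda_e^+)^\alpha+(1-p_e)(\Lambda_e^-)^\alpha]$, we get
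\[
\frac{\partial Z_\alpha}{\partial p_e}
=\E_0\big[(\Lambda_e^+)^\alpha-(\Lambda_e^-)^\alpha+\alpha(\Lambda_e^+)^{\alpha-1}(\Lambda_e^--\Lambda_e^+)\big],
\]
where graphs with $\Lambda_e^+=0$ contribute nothing. Apply \eqref{eqTaylor}, sum over $e$, and multiply by $-p(1-p)$.
\end{proof}

For a positive random variable $F$, write $\Ent(F)=\E[F\log F]-\E F\log\E F$.

\begin{lemma}\label{lemTwoPoint}
Let $0<a\le b$ and $s>-1$. If $F$ equals $b^s$ with probability $p$ and $a^s$ otherwise, then
\[
a\Ent(F)\le p(1-p)\,s^2\int_a^b(y-a)\,y^{s-1}\ud y.
\]
\end{lemma}
\begin{proof}
Both sides are homogeneous of degree $s+1$ in $(a,b)$, so take $a=1$. Both vanish at $b=1$. The derivative of the left side in $b$ is $-ps\,b^{s-1}\log(p+(1-p)b^{-s})$. It therefore suffices to show that
\[
-s\log\big(p+(1-p)b^{-s}\big)\le(1-p)s^2(b-1)\qquad(b\ge1).
\]
If $s\ge0$, concavity of the logarithm bounds the left side by $(1-p)s^2\log b$. If $-1<s<0$, then $\log(1+x)\le x$ bounds it by $(1-p)|s|(b^{|s|}-1)$, and $b^{|s|}-1\le|s|(b-1)$.
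\end{proof}

\begin{lemma}\label{lemEnt}
For $\alpha>0$ we have $\Ent_1(\Lambda^{\alpha-1})\le(\alpha-1)^2\cE_\alpha$.
\end{lemma}
\begin{proof}
By Fact~\ref{factSym}, the entropy of $\Lambda^{\alpha-1}$ is unchanged by conditioning on $\bH$. Given $\bH$, the pairs outside $\bH$ are present independently with probability $p$. Subadditivity of entropy for product measures \cite[Theorem 4.10]{BLM} gives
\[
\Ent_1(\Lambda^{\alpha-1})\le\sum_e\E_1\big[\1\{e\notin\bH\}\,h_e(G)\big].
\]
Here $h_e$ is the entropy of a variable equal to $(\Lambda_e^+)^{\alpha-1}$ with probability $p$ and to $(\Lambda_e^-)^{\alpha-1}$ otherwise. Since $e\notin\bH$ forces $\Lambda_e^->0$, we may set $h_e=0$ when $\Lambda_e^-=0$. The conditional law of $G$ has density $p^{-k}\1\{\bH\subseteq G\}$ with respect to $\PP_0$, and so
\[
\E_1\big[\1\{e\notin\bH\}\,h_e\big]=\E_0\big[p^{-k}\,\PP(\bH\subseteq G\setminus e\mid G)\,h_e\big]=\E_0[\Lambda_e^-h_e].
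\]
Now apply Lemma~\ref{lemTwoPoint} with $s=\alpha-1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propRenyi}]
The finite sum $Z_\alpha=\E_1\Lambda^{\alpha-1}$ is positive and real analytic in $(\alpha,u)$, and $Z_1=1$. Hence $R_\alpha$ is real analytic, including at $\alpha=1$. Lemma~\ref{lemDeriv} and direct differentiation give, for $\alpha\ne1$,
\begin{equation}\label{eqPartials}
\partial_uR_\alpha=\frac{\alpha\,\cE_\alpha}{Z_\alpha},
\qquad
\partial_\alpha R_\alpha=\frac{\Ent_1(\Lambda^{\alpha-1})}{(\alpha-1)^2Z_\alpha}.
\end{equation}
By Lemma~\ref{lemEnt}, $\alpha\,\partial_\alpha R_\alpha\le\partial_uR_\alpha$. This inequality and the first identity in \eqref{eqPartials} extend to $\alpha=1$ by continuity. Thus, for each $c>0$,
\[
\frac{\mathrm d}{\mathrm d\alpha}R_\alpha(c/\alpha)=\partial_\alpha R_\alpha-\frac1\alpha\,\partial_uR_\alpha\le0,
\]
which is the assertion.
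\end{proof}

\section{Overlaps and condensation}

Here we introduce the restricted second moment and use it to establish Theorem~\ref{thmCond}. Given a graph $G$ with $\Lambda(G)>0$, choose two copies $H_1,H_2$ of $H$ in $G$, uniformly and independently. These are samples from the posterior law of $\bH$. Form $S$ by keeping each edge of $H_1\cap H_2$ independently with probability $1-p$, and set
\[
r(G)=\E[\,|S|\mid G],\qquad w(G)=\PP(|S|\le D\mid G).
\]
If $\Lambda(G)=0$, set $r=0$ and $w=1$. By Markov's inequality, $1-w\le r/D$.

\begin{lemma}\label{lemOverlap}
The following hold.
\begin{enumerate}[(i)]
\item If $0\le f\le1$, then $\E_0[\Lambda^2wf]\le\chi_D^2+\E f(G_0\cup\bH\cup\bH')$.
\item If $0<\alpha\le2$, then $\E_0[\Lambda^\alpha r]\le2\cE_\alpha$.
\item $\E_1r$ is nondecreasing in $\lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $I=\bH\cap\bH'$. For fixed $G$,
\[
\Lambda(G)^2w(G)=\E\Big[p^{-2k}\1\{\bH\cup\bH'\subseteq G\}\sum_{j=0}^D\binom{|I|}j(1-p)^jp^{|I|-j}\Big].
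\]
Given the two copies, the event $\bH\cup\bH'\subseteq G$ has $\PP_0$-probability $p^{2k-|I|}$, and conditionally on it $G$ is distributed as $G_0\cup\bH\cup\bH'$. Hence
\[
\E_0[\Lambda^2wf]=\E\Big[f(G_0\cup\bH\cup\bH')\sum_{j=0}^D\binom{|I|}j\lambda^j\Big].
\]
Bound $f$ by $1$ in the terms with $j\ge1$.

(ii) Let $\pi_e=\PP_1(e\in\bH\mid G)=1-\Lambda_e^-/\Lambda$, with $\pi_e=0$ if $\Lambda=0$. Then $r=(1-p)\sum_e\pi_e^2$, and $\pi_e$ vanishes unless $e\in G$. Since $y^{\alpha-2}$ is nonincreasing,
\[
\E_0[\Lambda^\alpha\pi_e^2]=p\,\E_0\big[(\Lambda_e^+)^{\alpha-2}(\Lambda_e^+-\Lambda_e^-)^2\1\{\Lambda_e^+>0\}\big]
\le2p\,\E_0\int_{\Lambda_e^-}^{\Lambda_e^+}(y-\Lambda_e^-)\,y^{\alpha-2}\ud y.
\]
Multiply by $1-p$ and sum over $e$.

(iii) In the coupling of Section~\ref{secHyper}, $\bH\to G'\to G$ is a Markov chain. So $\pi_e(G)$ is the conditional expectation of $\PP_1(e\in\bH\mid G')$ given $G$, and $\E_1\pi_e^2$ is nondecreasing in $\lambda$ by Jensen's inequality. The factor $1-p$ is increasing in $\lambda$.
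\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmCond}]
Let $f=\min(1,1/\Lambda)$ and $g=\Lambda f=\Lambda\wedge1$, and put $\psi(G)=\E f(G\cup\bH')$. As functions of the edge set, $g$ is increasing while $f$ and $\psi$ are decreasing. Also $\E_0\psi=\E_1f=\E_0g$. Harris's inequality \cite{Harris} states that an increasing and a decreasing function are nonpositively correlated under a product measure. Therefore
\[
\E f(G_0\cup\bH\cup\bH')^2\le\E\big[f(G_0\cup\bH)f(G_0\cup\bH\cup\bH')\big]=\E_1[f\psi]=\E_0[g\psi]\le(\E_0g)^2.
\]
Lemma~\ref{lemOverlap}(i), applied to $f^2$, gives $\E_0[g^2w]\le\chi_D^2+(\E_0g)^2$. Since $g^2\le\Lambda^{1/2}$, Lemma~\ref{lemOverlap}(ii) gives $\E_0[g^2(1-w)]\le2\cE_{1/2}/D$. Adding these bounds and using Lemma~\ref{lemDeriv},
\[
\Var_0(g)-\chi_D^2\le\frac{2\cE_{1/2}}D=-\frac8D\,\partial_uZ_{1/2}.
\]
The right side is nonnegative and $0\le Z_{1/2}\le1$, so integration in $u$ proves \eqref{eqCond}.

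For the second assertion, let $\lambda=(1+\gamma/\sqrt D)\lambda_c$. By \eqref{eqCond} and \eqref{eqD}, there is $\lambda'\in[\lambda,\lambda e^{D^{-3/4}}]$ such that $g'=\Lambda_{\lambda'}\wedge1$ has variance $o(1)$. Monotonicity of $\TV$ and continuity of $T$ at $\gamma$ give $\TV(\lambda')\to T(\gamma)$. Hence $g'\to1-T(\gamma)$ in $L^1$, and the same is true of $\E_0[g'(G')\mid G]$. By \eqref{eqSprinkle},
\[
\Lambda_\lambda(G)\wedge1\ge\E_0[g'(G')\mid G],
\]
and the difference between the two sides has mean $\TV(\lambda')-\TV(\lambda)=o(1)$. Thus $\Lambda_\lambda\wedge1\to1-T(\gamma)$ in $L^1$. If $T(\gamma)>0$, it follows that $\PP_0(\Lambda\ge1)\to0$ and that $\Lambda\to1-T(\gamma)$. If $T(\gamma)=0$, then $\E_0|\Lambda-1|=2\TV(\lambda)\to0$.
\end{proof}

\section{Bounds on the total variation distance}

\subsection{The sharp threshold}

\begin{proof}[Proof of Theorem~\ref{thmSharp}]
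Let $\lambda'=\frac{1+\eta}{1-\eta}\lambda$. By Proposition~\ref{propRenyi} and \eqref{eqLowOrder},
\[
\frac1\eta\log\E_0\Lambda_\lambda^{1+\eta}=R_{1+\eta}(\lambda)\le R_{1-\eta}(\lambda')\le\frac1\eta\log\frac1{1-\TV(\lambda')},
\]
which is \eqref{eqMain}. Suppose that a test at $\lambda$ rejects with probability $q_i$ under $\PP_i$. H\"older's inequality gives $q_1^{1+\eta}\le q_0^\eta\,\E_0\Lambda_\lambda^{1+\eta}$. Taking $\eta=\eps/(2+\eps)$, we obtain
\[
1-\TV((1+\eps)\lambda)\le q_0^\eta/q_1^{1+\eta},
\]
and the second assertion follows.
\end{proof}

The same argument with the exponents $1/2$ and $2$ gives a bound that will control the numbers $a_J$. For every $D$,
\begin{equation}\label{eqCoeff}
1+\chi_D^2(\lambda/4)\le(1-\TV(\lambda))^{-2}.
\end{equation}

\subsection{The scaling window}

\begin{lemma}\label{lemMeanOverlap}
For $t\in(0,1)$, the value of $\E_1r$ at $(1-t)\lambda$ is at most $\dfrac8{t^2}\log\dfrac1{1-\TV(\lambda)}$.
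\end{lemma}
\begin{proof}
Call this value $\bar r$. By \eqref{eqPartials} and Lemma~\ref{lemOverlap}(ii) and (iii), we have $\partial_uR_1=\cE_1\ge\bar r/2$ between $(1-t)\lambda$ and $(1-t/2)\lambda$. In the variable $u$ this interval has length at least $t/2$. Since $R_1\ge0$, Proposition~\ref{propRenyi} and \eqref{eqLowOrder} give
\[
\frac{t\bar r}4\le R_1\big((1-t/2)\lambda\big)\le R_{1-t/2}(\lambda)\le\frac2t\log\frac1{1-\TV(\lambda)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmWindow}]
Work at $(1-t)\lambda$. We have $\E_0[\Lambda w]\ge1-\E_1r/D$. By Lemma~\ref{lemOverlap}(i) and the monotonicity of $\chi^2_D$, we also have $\E_0[\Lambda^2w^2]\le1+\chi_D^2(\lambda)$. Since $\TV=\E_0(1-\Lambda)_+\le\E_0|1-\Lambda w|$,
\[
\TV((1-t)\lambda)^2\le\E_0(1-\Lambda w)^2\le\chi_D^2(\lambda)+\frac{2\E_1r}D.
\]
Lemma~\ref{lemMeanOverlap} now gives the main inequality.

Assume \eqref{eqD}. The choice $\lambda=\lambda_c$ and $t=\gamma/\sqrt D$ yields the first asymptotic bound. For the second, take $\lambda=(1+\gamma/\sqrt D)\lambda_c$ and $t=1-\lambda_c/\lambda\sim\gamma/\sqrt D$. Then
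\[
\frac14\le o(1)+\frac{16+o(1)}{\gamma^2}\log\frac1{1-\TV(\lambda)},
\]
which rearranges to the claim.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corFriedgut}]
If (ii) holds, then \eqref{eqD} holds for some slowly growing $D$, and Theorem~\ref{thmWindow} gives (i). Conversely, \eqref{eqCoeff} gives
\[
1+(x/4)^{e(J)}a_J(\lambda_c)\le(1-\TV(x\lambda_c))^{-2}.
\]
So if (ii) fails, then $\limsup\TV(x\lambda_c)>0$ for every $x>0$, and (i) fails.

By \eqref{eqSNR}, condition (ii) says that $\lambda_c\rho_j\to0$ for each fixed $j$. It remains to check that $\lambda_c\rho\asymp1$, where $\rho=\max_i\rho_i$. At $\lambda=1/(2\rho)$ we have $4\TV^2\le\Var_0\Lambda\le\sum_{j=1}^k2^{-j}<1$, so $\lambda_c\rho\ge1/2$. At $\lambda=\lambda_c$, \eqref{eqCoeff} gives $(\lambda_c\rho_j/4)^j\le3$ for all $j$, so $\lambda_c\rho\le12$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corSmall}]
At $p=n^{-2/d}/4$, a given graph of average degree $d$ appears in $G(n,p)$ with probability at most $1/4$, by the first moment bound. Hence $\lambda_c\le4n^{2/d}$. Put
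\[
\lambda=2\lambda_c,\qquad L=\log(1+\lambda),\qquad\ell=\big\lfloor\tfrac c7\min(d,\log n)\big\rfloor,\qquad D=\ell^2.
\]
Then $L\le\log9+2(\log n)/d$, and so $(L+2)\ell\le c\log n$.

Let $h$ be the number of non-isolated vertices of $H$. A set $S\subseteq H$ that spans $v$ vertices lies in $\bH'$ with probability at most $(h/n)^v$, and its vertex set can be chosen in at most $h^v$ ways. Therefore
\[
\chi_D^2(\lambda)=\sum_{S\subseteq H,\ 1\le|S|\le D}\lambda^{|S|}\,\PP(S\subseteq\bH')\le\sum_{v\ge2}n^{-2cv}\sum_{j\le D}\binom{v^2}j\lambda^j.
\]
If $v\le\ell$, the inner sum is at most $(1+\lambda)^{v^2}\le e^{L\ell v}$. If $v>\ell$, it is at most $e^{L\ell^2}(ev^2/\ell^2)^{\ell^2}\le e^{(L+2)\ell v}$, because $1+2\log x\le2x$. In both cases it is at most $n^{cv}$, so $\chi_D^2(\lambda)=O(n^{-2c})$.
\end{proof}

\section{The likelihood ratio below the threshold}

We now prove Theorem~\ref{thmBelow}. Fix $\delta>0$ such that $\TV((1+\eps)\lambda)\le1-\delta$ for large $n$. Let $\lambda'=\sqrt{1+\eps}\,\lambda$, and define $\eta$ by $\frac{1+\eta}{1-\eta}=\sqrt{1+\eps}$. By \eqref{eqSprinkle}, Theorem~\ref{thmSharp}, \eqref{eqCoeff} and Lemma~\ref{lemMeanOverlap},
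\begin{equation}\label{eqApriori}
\E_0\Lambda_\lambda^{1+\eta}\le\E_0\Lambda_{\lambda'}^{1+\eta}\le\frac1\delta,
\qquad
a_J(\lambda)\le\frac{4^{e(J)}}{\delta^2},
\qquad
\E_1r\le C\ \text{ at }\lambda,
\end{equation}
where $C$ depends only on $\eps$ and $\delta$.

\begin{proof}[Proof of Theorem~\ref{thmBelow}(i)]
Let $g=\Lambda_{\lambda'}\wedge A$. Then $\E_0|\Lambda_{\lambda'}-g|\le A^{-\eta}/\delta$ and $\E_0g^2\le A$. Let $f$ be the projection of $\E_0[g(G')\mid G]$ onto the span of the $\xi_S$ with $|S|\le D$. By \eqref{eqSprinkle} and \eqref{eqFourier},
\[
\E_0|\Lambda_\lambda-f|\le A^{-\eta}/\delta+\sqrt A\,(1+\eps)^{-D/4}.
\]
This is at most $\theta$ if we choose first $A$ and then $D$ large. The multilinear polynomial $f$ is invariant under relabeling, so it is an affine combination of the counts $X_J$ with $e(J)\le D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmBelow}(ii)]
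It suffices to show that every subsequence has a further subsequence along which the conclusion holds. We may thus assume that $p$ converges, and that each fixed graph is contained in $H$ either for all large $n$ or for no large $n$. In the first case we call it \emph{present}. Let $J_1,J_2,\dots$ be the finite or infinite list of present connected graphs with at least one edge, and let $\cJ$ be the set of their finite disjoint unions, with repetitions allowed. If $J\notin\cJ$, then $a_J=0$ for large $n$.

For a graph $F$, possibly with isolated vertices, let $\mu_F=n^{v(F)}\lambda^{-e(F)}\asymp n^{v(F)}p^{e(F)}$. If $F$ is present and has no isolated vertices, then $1/\mu_F\le a_F=O(1)$, and \eqref{eqGeneric} forces $\mu_F\to\infty$. Since $\mu$ is multiplicative over components,
\begin{equation}\label{eqMu}
\mu_F\to\infty\quad\text{for every subgraph $F$, with $v(F)\ge1$, of a member of $\cJ$.}
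\end{equation}

\paragraph{Step 1: the planted means factorize.} Define the normalized signed count
\begin{equation}\label{eqY}
Y_J=n^{-v(J)/2}\sum_{\phi:V(J)\hookrightarrow[n]}\xi_{\phi(J)},
\end{equation}
where the sum is over injections. Let $\inj(J)$ be the number of injections that map $J$ into $H$. By \eqref{eqFourier},
\[
b_J:=\E_0[\Lambda Y_J]=n^{-v(J)/2}\lambda^{e(J)/2}\inj(J),
\qquad
a_J=(1+o(1))\frac{b_J^2}{\aut(J)}.
\]
So every $b_J$ is bounded, and $b_{J_i}\to\beta_i:=(c_{J_i}\aut(J_i))^{1/2}$.

Classify pairs of embeddings of $J$ and $J'$ into $H$ by the vertices that they identify. Each nontrivial identification produces a graph $K$ in which $J$ and $J'$ intersect in a subgraph $F$ with $v(F)\ge1$. Here $v(K)=v(J)+v(J')-v(F)$, and likewise for edges. Summing over the nontrivial identifications,
\[
b_Jb_{J'}=b_{J\sqcup J'}+\sum b_K\,\mu_F^{-1/2}=b_{J\sqcup J'}+o(1).
\]
Indeed, either $K$ is not present and $b_K=0$, or \eqref{eqMu} applies to $F$. Consequently, if $J\in\cJ$ has $m_i$ components isomorphic to $J_i$, then
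\begin{equation}\label{eqFactor}
b_J\to\prod_i\beta_i^{m_i},
\qquad
a_J\to\prod_i\frac{c_{J_i}^{m_i}}{m_i!},
\end{equation}
where we used $\aut(J)=\prod_im_i!\aut(J_i)^{m_i}$.

\paragraph{Step 2: the conditional mean of the limit.} Pass to a subsequence along which $(\Lambda,(Y_J)_{J\in\cJ})$ converges in law under $\PP_0$, with limit $(\Lambda_\infty,(U_J)_{J\in\cJ})$. By \eqref{eqMu} and Fact~\ref{factJanson}, the variables $U_i:=U_{J_i}$ are independent with laws $\cN(0,\aut(J_i))$, and the other $U_J$ are their Wick products. By \eqref{eqApriori}, Lemma~\ref{lemMoments} and H\"older's inequality, $\Lambda$ and each $\Lambda Y_J$ are uniformly integrable. Hence $\E\Lambda_\infty=1$ and $\E[\Lambda_\infty U_J]=\prod_i\beta_i^{m_i}$.

Put $\sigma_\ell^2=\sum_{i\le\ell}c_{J_i}$ and
\[
M_\ell=\exp\Big(\sum_{i\le\ell}\frac{\beta_iU_i}{\aut(J_i)}-\frac{\sigma_\ell^2}2\Big).
\]
This density shifts $U_i$ by $\beta_i$ for $i\le\ell$. So $\E[M_\ell U_J]=\prod_i\beta_i^{m_i}$ whenever the components of $J$ are among $J_1,\dots,J_\ell$. Thus $\Lambda_\infty-M_\ell$, which lies in $L^{1+\eta}$, is orthogonal to every polynomial in $U_1,\dots,U_\ell$. Polynomials are dense in $L^{1+1/\eta}$ of a Gaussian measure, so
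\[
\E[\Lambda_\infty\mid U_1,\dots,U_\ell]=M_\ell.
\]
Jensen's inequality and \eqref{eqApriori} give $e^{\eta(1+\eta)\sigma_\ell^2/2}=\E M_\ell^{1+\eta}\le1/\delta$. Hence $\sigma^2<\infty$. By martingale convergence, $M:=\E[\Lambda_\infty\mid U_1,U_2,\dots]$ has the law of $e^{\sigma W-\sigma^2/2}$, and $\E M^2=e^{\sigma^2}$.

\paragraph{Step 3: there is no other randomness.} For fixed $D$, \eqref{eqFactor} shows that $\lim(1+\chi_D^2)\le e^{\sigma^2}$. For fixed $A$, Lemma~\ref{lemOverlap}(i) and \eqref{eqApriori} give
\[
\E_0[\Lambda(\Lambda\wedge A)]\le\E_0[\Lambda^2w]+A\,\E_1[1-w]\le1+\chi_D^2+\frac{AC}D.
\]
Let $n$, $D$ and $A$ tend to infinity in this order. We obtain $\E\Lambda_\infty^2\le e^{\sigma^2}$. Therefore $\E(\Lambda_\infty-M)^2=\E\Lambda_\infty^2-\E M^2\le0$, and $\Lambda_\infty=M$. Finally, by \eqref{eqTV},
\[
\TV(\lambda)\to1-\E[M\wedge1]=2\Phi(\sigma/2)-1.\qedhere
\]
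\end{proof}

\section{The model with a fixed number of edges}

It remains to prove Theorem~\ref{thmGnm}. Let $\Lambda_j$ be the likelihood ratio of $\PP_1^j$ to $\PP_0^j$, which is again $X_H$ divided by its null mean. Adding a uniformly random absent edge maps $\PP_i^{j-1}$ to $\PP_i^j$ for $i=0,1$. In place of subadditivity of entropy we use the spectral gap of the Bernoulli--Laplace chain.

\begin{fact}[\cite{DS}]\label{factGap}
Let $1\le s\le M$. Let $A$ be a uniform $s$-subset of an $M$-set, and obtain $A'$ by deleting a uniform element of $A$. The chain that resamples $A$ given $A'$ has spectral gap $M/(s(M-s+1))\ge1/s$. Hence $\Var F(A)\le s\,\E(F(A)-F'(A'))^2$ for all functions $F$ and $F'$.
\end{fact}

\begin{lemma}\label{lemSlice}
For $0<\eta\le1/2$, let $V_j$ be the variance of $\Lambda_j^{-\eta/2}$ under $\PP_1^j$. Then $\sum_{j>k}V_j/j\le\eta$.
\end{lemma}
\begin{proof}
Let $G'\sim\PP_0^{j-1}$, and obtain $G$ by adding a uniformly random absent edge. Put
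\[
a=\Lambda_{j-1}(G'),\qquad b=\Lambda_j(G),\qquad I=\int_a^b(y-a)\,y^{-1-\eta}\ud y\ge0.
\]
The null mean of $X_H$ is proportional to $j(j-1)\cdots(j-k+1)$, so $b\ge a(j-k)/j$. Also $\E[a\mid G]=b$. Writing $z_j$ for the null mean of $\Lambda_j^{1-\eta}$, we deduce from \eqref{eqTaylor} that
\begin{equation}\label{eqGap}
z_j-z_{j-1}=\eta(1-\eta)\,\E I.
\end{equation}
Apply Fact~\ref{factGap} conditionally on $\bH$, with $s=j-k$. By Fact~\ref{factSym} and a change of measure,
\[
V_j\le(j-k)\,\E\big[a\,(b^{-\eta/2}-a^{-\eta/2})^2\,\1\{a>0\}\big].
\]
For $a>0$,
\[
a\,(b^{-\eta/2}-a^{-\eta/2})^2=\eta\,a^{1-\eta}\int_1^{b/a}(x^{\eta/2}-1)\,x^{-1-\eta}\ud x\le\frac{\eta^2}2\cdot\frac j{j-k}\cdot I,
\]
because $|x^{\eta/2}-1|\le\frac\eta2|x-1|\max(1,1/x)$ and $x\ge(j-k)/j$ on the range of integration. With \eqref{eqGap} this gives $V_j/j\le\eta(z_j-z_{j-1})$. The sum telescopes, and $0\le z_j\le1$.
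\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmGnm}]
Suppose that the conclusion fails. Then, along a subsequence and for some fixed $\delta>0$, we have $\TV(\PP_0^m,\PP_1^m)\le1-\delta$, while a test at $m'$ has power at least $\delta$ and Type-I error $q_0\to0$. Fix $\eta\in(0,1/2]$. Since $\sum_{m<j\le m'}1/j\ge\eps/(1+\eps)$, Lemma~\ref{lemSlice} provides $j\in(m,m']$ with $V_j\le\eta(1+\eps)/\eps$.

The total variation distance at $j$ is at most $1-\delta$. So $\min(1,1/\Lambda_j)$ has mean at least $\delta$ under $\PP_1^j$, and
\[
\PP_1^j(\Lambda_j\le2/\delta)\ge\delta/2.
\]
By adding $m'-j$ random edges we obtain a randomized test at $j$ with the same errors as the given test. Its power is at most $\PP_1^j(\Lambda_j\ge A)+Aq_0$ for every $A>0$, and so
\[
\PP_1^j\big(\Lambda_j\ge\delta/(2q_0)\big)\ge\delta/2.
\]
These two bounds imply that
\[
V_j\ge\frac{\delta^2}4\Big((\delta/2)^{\eta/2}-(2q_0/\delta)^{\eta/2}\Big)_+^2.
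\]
Letting $n\to\infty$ gives $\eta(1+\eps)/\eps\ge(\delta/2)^{2+\eta}$, which is false for small $\eta$.
\end{proof}

\appendix

\section{Properties of signed subgraph counts}

This appendix records the two properties of the counts \eqref{eqY} that were used above. All statements are under $\PP_0$. We assume that $p$ converges to a limit in $[0,1)$. Call a fixed graph $J$ without isolated vertices \emph{admissible} if $\mu_F\to\infty$ for all its subgraphs $F$ with $v(F)\ge1$.

\begin{fact}[Janson \cite{Janson94b}; see {\cite[Section 6.4]{JLR}}]\label{factJanson}
The variables $Y_J$, for admissible $J$, converge jointly in law to variables $U_J$. For distinct connected graphs $J_i$, the limits $U_{J_i}\sim\cN(0,\aut(J_i))$ are independent. If $J$ has $m_i$ components isomorphic to $J_i$, then $U_J$ is the Wick product
\[
U_J=\prod_i\aut(J_i)^{m_i/2}\,\mathrm{He}_{m_i}\big(U_{J_i}/\sqrt{\aut(J_i)}\big),
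\]
where $\mathrm{He}_m$ is the monic Hermite polynomial of degree $m$ for the standard Gaussian measure.
\end{fact}

The accompanying moment bound is standard, and we include its proof.

\begin{lemma}\label{lemMoments}
If $J$ is admissible, then $\E_0Y_J^q=O(1)$ for each even integer $q\ge2$.
\end{lemma}
\begin{proof}
Expand $Y_J^q$ as a sum over $q$ embeddings of $J$, with images $S_1,\dots,S_q$ and union $K$. There are finitely many overlap patterns. A term has mean zero unless every edge of $K$, and hence every vertex, lies in at least two of the $S_i$. Since $|\E_0\xi_e^j|=O(p^{1-j/2})$ for $j\ge2$, each remaining pattern contributes
\[
O\big(n^{v(K)-qv(J)/2}\,p^{e(K)-qe(J)/2}\big)=O\big(\mu_K\,\mu_J^{-q/2}\big).
\]
Let $A_i=S_i\cap\bigcup_{j<i}S_j$ and $B_i=S_i\cap\bigcup_{j>i}S_j$, where unions and intersections are taken for both vertices and edges. Then $A_i\cup B_i=S_i$, so $\mu_{A_i}\mu_{B_i}=\mu_J\,\mu_{A_i\cap B_i}$, with $\mu_\emptyset=1$. Building $K$ in increasing and in decreasing order of the index gives $\mu_K=\prod_i(\mu_J/\mu_{A_i})=\prod_i(\mu_J/\mu_{B_i})$. Multiplying these two expressions,
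\[
\mu_K^2=\mu_J^q\prod_i\mu_{A_i\cap B_i}^{-1}=O(\mu_J^q),
\]
because each $A_i\cap B_i$ is isomorphic to a subgraph of $J$.
\end{proof}

\end{document}
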